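\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cT}{\mathcal T_g}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\sH}{\mathsf H}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}
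\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Un}{U}
\title[Convolution of Higgs bundles]{Convolution of Higgs bundles over Teichm\"uller space and the failure of energy rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct an analogue of Katz's middle convolution on a closed surface of genus at least two. It is a finite, mapping class group equivariant morphism from the $\GL_r(\C)$-character variety to a $\PGL_N(\C)$-character variety. For every complex structure on the surface it commutes with scaling of the Higgs field, and on a dense open set it is a triholomorphic isometric immersion for the Hitchin metrics. It transforms spectral curves and energy as a block diagonal homomorphism would, yet its very general value is a Zariski dense representation. As a consequence, in every genus there are families of Zariski dense Anosov representations, of arbitrarily large dimension, whose members have the same energy function on Teichm\"uller space, the same spectral curve over every marked curve, and the same Jordan projection on every simple closed curve.
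\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $\Sigma$ be a closed connected oriented surface of genus $g\geq2$, with fundamental group $\pi$ and Teichm\"uller space $\cT$. For a complex reductive group $G$, write $\cX(G)=\Hom(\pi,G)/\!/G$. Every $X\in\cT$ identifies $\cX(G)$ with a moduli space of Higgs bundles on $X$~\cite{Hit87,Sim92,Sim94}. The character variety thereby acquires a $\C^*$-action, a Hitchin map, and a hyperk\"ahler metric on its smooth locus. All three depend on $X$.

The universal moduli space collects these structures over $\cT$. Its stable part is studied by Collier--Toulisse--Wentworth~\cite{CTW25} and Hitchin~\cite{Hit26}. Cao~\cite{Cao26} stratifies the polystable space for $\SL_r(\C)$ by orbit type and shows that the strata carry compatible vertical hyperk\"ahler and symplectic structures. These strata are defined by reductions of structure group. More generally, a homomorphism $G'\to G$ of reductive groups induces a map of character varieties that respects the Higgs structures of all curves at once. We ask whether there are such maps of a different origin.

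A reductive representation $\sigma$ traces out an isomonodromic leaf of the universal moduli space. Along this leaf, the squared norm of the Higgs field is the \emph{energy function} $E_\sigma\colon\cT\to\mathbb R$. It is plurisubharmonic~\cite{Tol12}, and it is proper for convex cocompact, Hitchin, and maximal symplectic representations~\cite{GW07,Lab08}. Hitchin recovers the complex structure of the universal moduli space from it~\cite{Hit26}. The problem of \emph{energy rigidity} asks whether $E_\sigma$ determines $\sigma$. Compact factors of the Zariski closure contribute no energy, so the natural setting is that of Zariski dense, unbounded representations into a simple group. Slegers~\cite{Sle21} proves rigidity for hyperbolic surfaces and Kleinian surface groups by recovering the simple length spectrum from the energy. Rigidity theorems for simple length spectra are known for Kleinian surface groups and Hitchin representations~\cite{BC17,BCL20}; see also~\cite{Hil26}.

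We answer the first question affirmatively, and we use the answer to disprove energy rigidity.

\subsection{The convolution}
Fix $r\geq1$ and an odd prime $\ell$ not dividing $g$. Put
\[
 d=\ell^g,\qquad N=(2g-1)rd.
\]
We compare our construction with the block diagonal homomorphism
\[
 j\colon\GL_r(\C)\longrightarrow\PGL_N(\C),\qquad
 j(A)=\bigl[(A\otimes1_d)\oplus1_{N-rd}\bigr].
\]
Metrics and energies are defined by the form $B(x,y)=\tr(xy)-N^{-1}\tr x\tr y$ on $\mathfrak{pgl}_N$, and by $j^*B$ on $\mathfrak{gl}_r$. On $\mathfrak{sl}_r$, the form $j^*B$ is $d$ times the trace form.

\begin{alphthm}\label{thm:A}
There is a finite morphism
\[
 \Phi\colon\cX(\GL_r(\C))\longrightarrow\cX(\PGL_N(\C)),
\]
equivariant under the mapping class group, and a dense Zariski open set $\cU\subset\cX(\GL_r(\C))$, such that $\Phi(V)$ has Zariski dense image in $\PGL_N(\C)$ for all but countably many $V\in\cU$.
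\end{alphthm}

Write $\Hit_X(\sigma)$ for the characteristic polynomial of the trace-free Higgs field of $\sigma\in\cX(\PGL_N(\C))$ on $X$.

\begin{alphthm}\label{thm:B}
For every $X\in\cT$, the following hold.
\begin{enumerate}
\item The map $\Phi$ commutes with the $\C^*$-actions defined by $X$.
\item One has $\Hit_X(\Phi(V))=\Hit_X(j\circ V)$ for every $V$.
\item The restriction $\Phi|_{\cU}$ is a triholomorphic isometric immersion for the Hitchin metrics of $X$.
\item One has $E_{\Phi(V)}(X)=E_{j\circ V}(X)+e_0$, where $e_0$ depends on neither $V$ nor $X$.
\end{enumerate}
\end{alphthm}

Thus $\mathrm{id}\times\Phi$ maps the universal moduli space of rank $r$ to that of rank $N$, and takes isomonodromic leaves to isomonodromic leaves. On every curve, $\Phi(\cU)$ is an immersed totally geodesic hyperk\"ahler submanifold that admits no reduction of structure group. The expected relation between invariant subvarieties and hyperk\"ahler geometry is discussed in~\cite[Conjecture~1.10.5 and Remark~1.10.7]{Inv26}.

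The model for $\Phi$ is Katz's middle convolution on the punctured sphere~\cite{Kat96}. Its Higgs version is discussed in~\cite{Sim09}, and its relation with the Long--Moody construction in~\cite{HN23}. Katz uses a rank-one kernel with nontrivial monodromy about the diagonal. A closed surface has no such kernel, and we use a finite Heisenberg representation in its place. Mapping class group actions on homology with these coefficients were introduced by Blanchet--Palmer--Shaukat~\cite{BPS21}. For trivial $V$, our construction is a summand of the cohomology of a Kodaira--Parshin family of branched covers; compare~\cite{Kod67,LL24}. What we add is the variable local system $V$ and the results on the map that it defines.

\subsection{Energy and simple lengths}
The Jordan projection of an element of $\PGL_N(\C)$ is the ordered list of logarithms of the moduli of its eigenvalues, normalized to have sum zero. Let $\mathcal N_n=\Hom(\pi,\Un(n))/\Un(n)$. This compact space has real dimension $2(g-1)n^2+2$.

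\begin{alphthm}\label{thm:C}
Let $\rho\colon\pi\to\SL_2(\C)$ be quasi-Fuchsian. For every sufficiently large prime $\ell$ and every $n\geq1$, the representations
\[
 \sigma_U=\Phi(\rho\otimes U)\colon\pi\longrightarrow\PGL_N(\C),
 \qquad U\in\mathcal N_n,\quad N=2(2g-1)n\ell^g,
\]
have the following properties.
\begin{enumerate}
\item The map $U\mapsto[\sigma_U]$ is finite-to-one.
\item Every $\sigma_U$ is Anosov, hence discrete and faithful. It is Zariski dense for $U$ in a dense open subset of $\mathcal N_n$.
\item The energy function $E_{\sigma_U}$ on $\cT$ is independent of $U$.
\item For every $X\in\cT$, the polynomial $\Hit_X(\sigma_U)$ is independent of $U$.
\item For every simple closed curve $\gamma$, the Jordan projection of $\sigma_U(\gamma)$ is independent of $U$.
\end{enumerate}
\end{alphthm}

Energy rigidity and simple length rigidity therefore fail even locally among Zariski dense Anosov representations. Knowing every spectral curve along the isomonodromic leaf does not restore rigidity. By contrast, the marked length spectrum of all closed curves determines a Zariski dense representation up to automorphism~\cite{DK00}. Our examples have rank exponential in $g$ and are not Borel Anosov. We make no claim about small rank or about Hitchin components.

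\subsection*{Organization of the paper}
Section~\ref{sec:prelim} states the results that we quote. Section~\ref{sec:convolution} defines $\Phi$, computes it on simple loops, and realizes it in a family of branched covers. Section~\ref{sec:density} proves Zariski density. Section~\ref{sec:higgs} computes the Higgs field and the Goldman form and proves Theorems~\ref{thm:A} and~\ref{thm:B}. Section~\ref{sec:anosov} proves Theorem~\ref{thm:C}.

\section{Preliminaries}\label{sec:prelim}
We recall the geometry of the Higgs moduli space, two theorems on direct images, and the finite Heisenberg representation.

\subsection{Character varieties and Higgs bundles}\label{sec:nah}
Fix $X\in\cT$. We use the following facts from~\cite{Hit87,Sim92,Sim94}. The nonabelian Hodge correspondence is a homeomorphism, compatible with tensor products, pullbacks, and homomorphisms of reductive groups. The $\C^*$-action and the energy are continuous, and the Hitchin map is continuous and proper. The variety $\cX(\GL_r(\C))$ is irreducible.

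At an irreducible representation whose centralizer is the center, $\cX(G)$ is smooth and hyperk\"ahler. The complex structure $I$ is that of Higgs bundles, $J$ is that of the character variety, and $K=IJ$. The Goldman form
\[
 \Omega(v_1,v_2)=\langle B(v_1\cup v_2),[\Sigma]\rangle
\]
is a universal constant times $\omega_K+i\omega_I$. Multiplication of the Higgs field by $i$ carries $J$ to $K$, up to a universal sign. The energy is a universal constant times a moment map for the circle action with respect to $\omega_I$. As $X$ varies, the differential of $E_\sigma$ is given by the Hopf differential $B(\varphi,\varphi)$, again with a universal constant~\cite{Wen07}.

A representation $\sigma\colon\pi\to\PGL_N(\C)$ is \emph{$k$-Anosov} if the ratio of the $k$th and $(k+1)$st singular values of $\sigma(\gamma)$ is at least $C^{-1}e^{\nu|\gamma|}$, for some $C,\nu>0$ and all $\gamma\in\pi$. Here $|\gamma|$ is word length. This agrees with the dynamical definition~\cite{KLP18,BPS19}.

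\subsection{Direct images}
The first theorem goes back to Simpson~\cite{Sim93}. In this form it is the case of an empty divisor in the main theorem of~\cite{DPS16}, which rests on~\cite{Sab05}.

\begin{thm}\label{thm:direct}
Let $f\colon Y\to C$ be a smooth morphism from a smooth projective surface onto a smooth projective curve. Let $\mathbb V$ be a semisimple local system on $Y$, with Higgs bundle $(E,\varphi)$. Then $R^1f_*\mathbb V$ is semisimple, and its Higgs bundle is canonically
\[
 \mathbb R^1f_*\mathcal D,\qquad
 \mathcal D=[E\xrightarrow{\ \varphi\ }E\otimes\Omega^1_{Y/C}].
\]
Its Higgs field is the connecting homomorphism of
\[
 0\longrightarrow f^*K_C\otimes\mathcal D[-1]
 \longrightarrow(E\otimes\Omega_Y^\bullet,\varphi\wedge)
 \longrightarrow\mathcal D\longrightarrow0.
\]
\end{thm}

A local system of finitely generated projective modules over a ring $R$ has a class in the cohomology theory defined by the algebraic $K$-theory spectrum $K(R)$. The second theorem is the Riemann--Roch theorem of Dwyer--Weiss--Williams~\cite[Introduction and Section~8]{DWW03}.

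\begin{thm}\label{thm:dww}
Let $p\colon Z\to C$ be a smooth bundle with compact fibers, possibly with boundary, and let $\cL$ be a local system of finitely generated projective $R$-modules on $Z$. Suppose that the fiberwise homology groups form local systems $\cH_i$ of projective $R$-modules. Then
\[
 \sum_i(-1)^i[\cH_i]=\tau^*[\cL],
\]
where $\tau^*$ is the Becker--Gottlieb transfer of $p$.
\end{thm}

For oriented fibers, the transfer in ordinary cohomology is $\tau^*\alpha=p_*(e\cup\alpha)$. Here $e$ is the Euler class of the vertical tangent bundle relative to the outward normal field.

\subsection{Point pushing and the Heisenberg representation}\label{sec:heis}
Let $F$ be the fundamental group of $\Sigma$ minus an open disc, based on the boundary. It is free on $a_1,b_1,\ldots,a_g,b_g$, and the boundary is
\[
 c=[a_1,b_1]\cdots[a_g,b_g],\qquad [a,b]=aba^{-1}b^{-1}.
\]
The mapping class group of this bordered surface is $\Gamma=\{\phi\in\Aut F:\phi(c)=c\}$. It maps onto the group of orientation-preserving automorphisms of $\pi$, and the kernel is generated by conjugation by $c$. Let $\cP\subset\Gamma$ be the preimage of the inner automorphisms. This is the disc-pushing subgroup, the fundamental group of the unit tangent bundle of $\Sigma$~\cite[Chapters~4 and~8]{FM12}. Since $\pi$ has trivial center, we obtain a surjection $\cP\to\pi$.

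Put $\zeta=e^{2\pi i/\ell}$, and let $\omega\in\mu_\ell$ satisfy $\omega^g=\zeta$. Let $a_i$ and $b_i$ act on the $i$th factor of $\C^d=(\C^\ell)^{\otimes g}$ by clock and shift matrices of order $\ell$ with commutator $\omega$. This defines an irreducible representation
\[
 h\colon F\longrightarrow\Un(d),\qquad h(c)=\zeta.
\]
Its image $\sH$ has order $\ell^{2g+1}$, exponent $\ell$, and center $\mu_\ell$. For $\phi\in\Gamma$, the matrices $h(\phi a_i)$ and $h(\phi b_i)$ satisfy the same power and commutator relations as $h(a_i)$ and $h(b_i)$. The finite Stone--von Neumann theorem gives a unitary matrix $w_\phi$, unique up to a scalar, with
\[
 h(\phi x)=w_\phi h(x)w_\phi^{-1}.
\]

Suppose that $\phi\in\cP$ lies over the image in $\pi$ of $s\in F$. Then $\phi(x)=n_x\,sxs^{-1}$, where $n_x$ is a product of conjugates of $c^{\pm1}$. The map $x\mapsto h(n_x)$ is a character with values in $\mu_\ell$. The commutator pairing of $\sH$ is nondegenerate, so we may take
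\begin{equation}\label{eq:inner}
 w_\phi=h(s)D,\qquad D\in\sH,\qquad Dh(x)D^{-1}=h(n_x)h(x).
\end{equation}
Finally, let $\pi_\ell$ be the kernel of $\pi\to H_1(\Sigma;\Z/\ell)$.

\section{The convolution}\label{sec:convolution}
The representation $\Phi(V)$ is the monodromy of $H^1(\Sigma\setminus\{p\},V\otimes h)$ as the point $p$ moves. We describe it first by cocycles and then by branched covers.

\subsection{Definition}
For $V\colon\pi\to\GL_r(\C)$, let $L=V\otimes h$ act on $M=\C^r\otimes\C^d$. A cocycle is a map $u\colon F\to M$ with $u(xy)=u(x)+L(x)u(y)$. Evaluation on the generators identifies the space of cocycles with $M^{2g}$. The coboundary $\delta v(x)=(1-L(x))v$ satisfies $\delta v(c)=(1-\zeta)v$. Hence
\[
 \cK_V=\{u:u(c)=0\}
\]
is a complement to the coboundaries. It is isomorphic to $H^1(F,L)$ and has dimension $N$.

For $\phi\in\cP$ over $\gamma\in\pi$, the matrix $W_\phi=V(\gamma)\otimes w_\phi$ satisfies $L(\phi x)=W_\phi L(x)W_\phi^{-1}$. Therefore
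\[
 R_\phi u=W_\phi^{-1}\,u\circ\phi
\]
is an automorphism of $\cK_V$, and $R_{\phi\psi}=R_\psi R_\phi$ up to a scalar. Conjugation by $c$ acts by a scalar, because $u(cxc^{-1})=\zeta u(x)$.

\begin{defn}
The \emph{convolution} of $V$ is the representation $\Phi(V)\colon\pi\to\PGL(\cK_V)$ given by $\Phi(V)(\gamma)=[R_\phi^{-1}]$.
\end{defn}

\begin{lem}\label{lem:morphism}
The convolution induces a morphism $\Phi\colon\cX(\GL_r(\C))\to\cX(\PGL_N(\C))$ that is equivariant under the mapping class group.
\end{lem}

\begin{proof}
The spaces $\cK_V$ form an algebraic vector bundle on $\Hom(\pi,\GL_r(\C))$, and each $R_\phi$ is a bundle automorphism. Local frames give a morphism to $\cX(\PGL_N(\C))$. It is invariant under conjugation of $V$, so it descends. For $\psi\in\Gamma$, the map
\begin{equation}\label{eq:transport}
 \cK_V\longrightarrow\cK_{V\circ\psi},\qquad
 u\longmapsto(1\otimes w_\psi^{-1})\,u\circ\psi,
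\end{equation}
conjugates $R_{\psi\phi\psi^{-1}}$ to $R_\phi$, up to a scalar. Thus $\Phi(V\circ\psi)$ is conjugate to $\Phi(V)\circ\psi$.
\end{proof}

\subsection{Simple loops}
For $s\in F$, define $\ev_s\colon\cK_V\to M$ by $\ev_s(u)=u(s)$. Then
\begin{equation}\label{eq:ev}
 \ev_{st}=\ev_s+L(s)\ev_t,\qquad \ev_{s^{-1}}=-L(s)^{-1}\ev_s.
\end{equation}
Call $s$ \emph{simple} if it is represented by an embedded based loop that is essential in $\Sigma$. Up to inversion and the action of $\Gamma$, such an element is $a_1$ or one of the elements $c_k=[a_1,b_1]\cdots[a_k,b_k]$ with $1\leq k<g$.

\begin{lem}\label{lem:simple}
For every simple $s$, the element $\Phi(V)(s)^\ell$ has a representative $T_s\in\GL(\cK_V)$ such that
\[
 T_s=1\ \text{ on }\ker\ev_s,\qquad
 \ev_s\circ T_s=(V(s)^\ell\otimes1)\circ\ev_s.
\]
\end{lem}

\begin{proof}
By~\eqref{eq:transport} and~\eqref{eq:ev}, it suffices to treat $s=a_1$ and $s=c_k$. In both cases put $s'=c^{-1}s$. If $u\in\ker\ev_s$, then $u(s')=0$.

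For $s=a_1$, define $\phi$ by
\[
 a_1\mapsto a_1,\qquad b_1\mapsto s'b_1a_1^{-1},\qquad
 y\mapsto s'y(s')^{-1}
\]
for every other generator $y$. This automorphism fixes $c$ and induces conjugation by $a_1$ on $\pi$. We may take $W_\phi=L(a_1)D$ with $D=1\otimes h(a_1)^{-g}$. For $u\in\ker\ev_s$ and every generator $y$, we find $(R_\phi u)(y)=\zeta^{-1}D^{-1}u(y)$.

For $s=c_k$, let $\phi$ conjugate the first $2k$ generators by $s$ and the others by $s'$. Again $\phi$ fixes $s$ and $c$, and we may take $W_\phi=L(s)$. For $u\in\ker\ev_s$, the cocycle $R_\phi u$ equals $u$ on the first $2k$ generators and $\zeta^{-1}u$ on the others.

In both cases $R_\phi^\ell=1$ on $\ker\ev_s$. Moreover $\ev_sR_\phi=W_\phi^{-1}\ev_s$ and $W_\phi^\ell=V(s)^\ell\otimes1$. We take $T_s=R_\phi^{-\ell}$.
\end{proof}

\begin{lem}\label{lem:coordinates}
Suppose that $V(y)^\ell$ has no eigenvalue $1$ for any generator $y$. Then evaluation on any $2g-1$ of the generators is an isomorphism $\cK_V\to M^{2g-1}$. The maps $\ev_{c_k}$, $1\leq k<g$, are surjective.
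\end{lem}

\begin{proof}
Put $A_i=L(a_i)$ and $B_i=L(b_i)$. The hypothesis implies that $1-A_i$ and $1-B_i$ are invertible. With $c_0=1$ and $c_g=c$, the cocycle rule gives
\[
 u(c_k)=\sum_{i\leq k}L(c_{i-1})
 \Bigl((1-A_iB_iA_i^{-1})u(a_i)+A_iB_i(1-A_i^{-1})B_i^{-1}u(b_i)\Bigr).
\]
Every coefficient is invertible. The equation $u(c)=0$ can therefore be solved for the value on any one generator. For the last assertion, we use $u(b_1)$ to prescribe $u(c_k)$ and then solve for $u(b_g)$.
\end{proof}

\begin{prop}\label{prop:jordan}
For every $V$ and every simple closed curve $\gamma$, the elements $\Phi(V)(\gamma)$ and $j(V(\gamma))$ have the same Jordan projection.
\end{prop}

\begin{proof}
By equivariance we may represent $\gamma^{\pm1}$ by $s=a_1$ or $s=c_k$. Under the hypothesis of Lemma~\ref{lem:coordinates}, the map $\ev_s$ is surjective. Lemma~\ref{lem:simple} then shows that $T_s$ has the eigenvalues of $(V(s)^\ell\otimes1_d)\oplus1_{N-rd}$. That hypothesis holds after an arbitrarily small twist of $V$ by a character, so the general case follows by continuity.
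\end{proof}

\subsection{A family of branched covers}\label{sec:family}
Fix $X\in\cT$, and let $\varpi\colon C\to X$ be the cover defined by $\pi_\ell$. Let $\Delta\subset X\times C$ be the graph of $\varpi$.

\begin{lem}\label{lem:extend}
The representation $h$ of the fiber group extends to a homomorphism $\widetilde h\colon\pi_1((X\times C)\setminus\Delta)\to\sH$.
\end{lem}

\begin{proof}
Let $P$ be the fundamental group of the complement of the diagonal in $X\times X$, based on the boundary of a tubular neighborhood of the diagonal. The second projection makes $P$ an extension of $\pi$ by $F$. The boundary circle bundle has fundamental group $\cP$, and $P=F\cP$.

By~\eqref{eq:inner}, the subgroup $\ker h$ is normal in $P$, and $P/\ker h$ acts on its subgroup $\sH$ by inner automorphisms. The centralizer of $\sH$ is therefore a central extension of $\pi$ by $\mu_\ell$. Its class in $H^2(\pi;\Z/\ell)$ vanishes on $\pi_\ell$, since $\ell$ divides the degree of $\varpi$. Thus the preimage of $\pi_\ell$ in $P/\ker h$ is $\sH\times\pi_\ell$. We project to $\sH$.
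\end{proof}

Let $Y\to X\times C$ be the branched $\sH$-cover defined by $\widetilde h$, with projections $q\colon Y\to X$ and $f\colon Y\to C$. Its inertia group along $\Delta$ is the center $\mu_\ell$. Near a ramification point there are coordinates $(w,t)$ in which
\begin{equation}\label{eq:local}
 f(w,t)=t,\qquad q(w,t)=t+w^\ell.
\end{equation}
Thus $Y$ is a smooth projective surface and $f$ is smooth.

Let $\cL=\mathrm{pr}_X^*V\otimes\widetilde h$, a local system on $(X\times C)\setminus\Delta$. Its monodromy about $\Delta$ is $\zeta\ne1$, so its local cohomology there vanishes. Hence
\begin{equation}\label{eq:summand}
 \cH_V:=R^1\mathrm{pr}_{C*}\cL
 =\bigl(R^1f_*q^*V\otimes\C^d\bigr)^{\sH}.
\end{equation}
If $\phi\in\cP$ lies over $\gamma\in\pi_\ell$, then $\cL(\phi)=V(\gamma)\otimes\widetilde h(\phi)$ is a scalar multiple of $W_\phi$. It follows that the projectivization of $\cH_V$ is $\Phi(V)|_{\pi_\ell}$. Theorem~\ref{thm:direct} now gives the following.

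\begin{lem}\label{lem:reductive}
If $V$ is semisimple, then the image of $\Phi(V)$ has reductive Zariski closure.\qed
\end{lem}

\section{Zariski density}\label{sec:density}
Let $\cS\subset F$ consist of the $4g$ letters of the word $c$ and the products $st$ of two consecutive letters. The bordered surface is obtained from a polygon with $4g+1$ sides, and these elements are sides and diagonals of that polygon. They are simple and have nonzero homology classes.

\begin{prop}\label{prop:dense}
Let $V_0\colon\pi\to\GL_r(\C)$ be irreducible on $\pi_\ell$. Let $\chi\colon\pi\to\C^*$ be a character such that, for every $s\in\cS$, no positive power of $\chi(s)$ lies in the group generated by the eigenvalues of $V_0(s)$. Then $\Phi(V_0\otimes\chi)$ has Zariski dense image.
\end{prop}

For fixed $V_0$, the hypothesis on $\chi$ holds for almost every unitary character.

\begin{proof}
Put $V=V_0\otimes\chi$ and $\cK=\cK_V$. Let $\fg\subset\mathfrak{gl}(\cK)$ be the Lie algebra of the preimage of the Zariski closure of $\Phi(V)(\pi)$. It acts semisimply by Lemma~\ref{lem:reductive}.

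We first find projections in $\fg$. Let $s\in\cS$, and let $\lambda_1,\ldots,\lambda_r$ be the eigenvalues of $V(s)^\ell$. Every relation $\prod\lambda_i^{m_i}=1$ has $\sum m_i=0$, by the hypothesis on $\chi$. In particular, no $\lambda_i$ equals $1$. By Lemma~\ref{lem:simple}, the Zariski closure of $\langle T_s\rangle$ contains the one-parameter group that fixes $\ker\ev_s$ and scales all other generalized eigenspaces by a common factor. Thus $\fg$ contains a projection $e_s$ with kernel $\ker\ev_s$.

Let $s,t$ be consecutive letters of $c$. By Lemma~\ref{lem:coordinates} and~\eqref{eq:ev}, any two of $\ev_s,\ev_t,\ev_{st}$ map $\cK$ onto $M\oplus M$. Put $\alpha=1/(2g-1)$. For distinct $x,y\in\{s,t,st\}$, we obtain
\begin{equation}\label{eq:ranks}
 \dim\ker e_x=(1-\alpha)N,\qquad
 \dim(\ker e_x\cap\ker e_y)=(1-2\alpha)N.
\end{equation}

We next show that an endomorphism $\Theta$ commuting with all the $e_s$ is scalar. It preserves each kernel, so $\ev_s\Theta=\theta_s\ev_s$ for a unique $\theta_s\in\End M$. For consecutive letters $s,t$, equation~\eqref{eq:ev} and joint surjectivity give $\theta_{st}=\theta_s$ and
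\begin{equation}\label{eq:theta}
 \theta_t=L(s)^{-1}\theta_sL(s)=\theta_{s^{-1}}.
\end{equation}
Reading along $c$, we find
\[
 \theta_{b_i}=\theta_{a_i^{-1}}=\theta_{b_i^{-1}}=\theta_{a_i},\qquad
 \theta_{a_{i+1}}=\theta_{b_i}.
\]
Hence all these endomorphisms are equal, and by~\eqref{eq:theta} their common value commutes with $L$. The preimage of $\pi_\ell$ in $F$ acts by scalars on $\C^d$ and irreducibly on $\C^r$. The span of $L(F)$ therefore contains $\End(\C^r)\otimes1$, and then also $1\otimes h(F)$. So $L$ is irreducible and $\Theta$ is scalar.

It follows that $\fg$ acts irreducibly. Write $\fg=\C\oplus\fg_1\oplus\cdots\oplus\fg_k$ with $\fg_i$ simple, and decompose $\cK$ as the corresponding tensor product. A semisimple element with nonzero components in two simple factors has at least three eigenvalues. Each $e_s$ thus lies in some $\C\oplus\fg_i$. If $e_x$ and $e_y$ in~\eqref{eq:ranks} belonged to different factors, their common kernel would have dimension $(1-\alpha)^2N$, a contradiction. Hence all the $e_s$ belong to the same factor. Their commutant is scalar, so $k=1$.

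We now use the classification of irreducible representations of simple Lie algebras in which a semisimple element has exactly two eigenvalues~\cite[Section~1.3, Table~1.3.9]{Del79}. Outside type $A$, these are standard or spin representations, and the two multiplicities are equal. Since $\alpha<1/2$, we have $\fg_1=\mathfrak{sl}_m$ and $\cK=\Lambda^p\C^m$, where we may assume $p\leq m/2$.

Suppose $p\geq2$. An element with two eigenvalues on $\Lambda^p\C^m$ has a line and a hyperplane $H$ as its eigenspaces in $\C^m$. Its larger eigenspace in $\cK$ is $\Lambda^pH$. The intersection of two such spaces has dimension at least $\binom{m-2}{p}$. But~\eqref{eq:ranks} gives the dimension
\[
 \binom mp-2\binom{m-1}{p-1}=\binom{m-2}{p}-\binom{m-2}{p-2},
\]
which is smaller. Thus $p=1$ and $\fg=\mathfrak{gl}(\cK)$.
\end{proof}

\begin{defn}\label{defn:U}
Let $\cU\subset\cX(\GL_r(\C))$ be the set of irreducible $V$ for which $\Phi(V)$ acts irreducibly on $\mathfrak{pgl}_N$.
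\end{defn}

This set is Zariski open. It is nonempty by Proposition~\ref{prop:dense}, hence connected and dense. Its points and their images under $\Phi$ are smooth points of the character varieties. For $V\in\cU$, the Lie algebra of the Zariski closure of $\Phi(V)(\pi)$ is an invariant subspace of $\mathfrak{pgl}_N$. The image of $\Phi(V)$ is therefore finite or Zariski dense.

\section{Higgs fields and the hyperk\"ahler metric}\label{sec:higgs}
We fix $X\in\cT$ and keep the family of Section~\ref{sec:family}. The two direct image theorems compute the Higgs field and the Goldman form. The circle action then determines the metric.

\subsection{Scaling and spectral curves}
Let $V$ be semisimple, with Higgs bundle $(E,\varphi)$ on $X$. By Theorem~\ref{thm:direct} and~\eqref{eq:summand}, the Higgs bundle of $\cH_V$ is
\begin{equation}\label{eq:higgs}
 \bigl(\mathbb R^1f_*\mathcal D\otimes\C^d\bigr)^{\sH},\qquad
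 \mathcal D=[q^*E\xrightarrow{\ q^*\varphi\ }q^*E\otimes\Omega^1_{Y/C}].
\end{equation}

\begin{prop}\label{prop:scaling}
For every $z\in\C^*$, one has $\Phi(z\cdot V)=z\cdot\Phi(V)$.
\end{prop}

\begin{proof}
Multiplication by $z^i$ in degree $i$ identifies the absolute and relative Dolbeault complexes of $q^*\varphi$ with those of $zq^*\varphi$. This identification commutes with $\sH$ and multiplies the connecting homomorphism by $z$. Thus $\cH_{z\cdot V}\cong z\cdot\cH_V$.

After conjugation, the representations $\sigma_1=\Phi(z\cdot V)$ and $\sigma_2=z\cdot\Phi(V)$ therefore agree on the normal subgroup $\pi_\ell$. For $\gamma\in\pi$, the element $\sigma_1(\gamma)^{-1}\sigma_2(\gamma)$ centralizes $\sigma_1(\pi_\ell)$. It is trivial when $\sigma_1$ is Zariski dense. By Proposition~\ref{prop:dense}, this proves the assertion for a dense set of $V$. Continuity gives it for all $V$.
\end{proof}

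\begin{prop}\label{prop:spectral}
One has $\Hit_X(\Phi(V))=\Hit_X(j\circ V)$.
\end{prop}

\begin{proof}
Both sides are continuous in $V$. After adding a small scalar one-form to $\varphi$, we may assume that $\det\varphi$ is not identically zero. We work over a disc in $C$ whose image in $X$ avoids the zeros of $\det\varphi$.

The differential of $\mathcal D$ is injective. Its cokernel is a direct sum $\cQ_0\oplus\cQ_1$, where $\cQ_0$ is supported over the zeros of $\det\varphi$ and $\cQ_1$ on the ramification curve. Both supports are finite over the disc, and
\[
 \mathbb R^1f_*\mathcal D=f_*\cQ_0\oplus f_*\cQ_1.
\]
The Higgs field of Theorem~\ref{thm:direct} acts on a local section of the cokernel by lifting it to $q^*E\otimes\Omega^1_Y$ and taking the wedge product with $q^*\varphi$.

Write $\varphi=\varphi_0(x)\,dx$ in a coordinate on $X$. Near the support of $\cQ_0$, the pair $(x,t)$ is a coordinate system on $Y$. A section lifts to a multiple of $dx$, so the Higgs field vanishes on $f_*\cQ_0$.

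Near a ramification point, equation~\eqref{eq:local} gives
\[
 q^*\varphi=\varphi_0(t+w^\ell)\,(dt+\ell w^{\ell-1}dw).
\]
Since $\varphi_0$ is invertible there, this point contributes
\[
 E_{\varpi(t)}\otimes\operatorname{span}\{dw,\,w\,dw,\ldots,w^{\ell-2}dw\}
\]
to the fiber of $f_*\cQ_1$ at $t$. The Higgs field acts on it by $(\varphi_0(t)\otimes1)\,dt$.

The inertia group $\mu_\ell$ acts on the second factor through each nontrivial character exactly once, and $\sH$ permutes the ramification points of a fiber transitively. The representation of $\sH$ induced from a nontrivial central character is the sum of $d$ copies of the irreducible representation with that central character. Thus $f_*\cQ_1$ contributes $(E\otimes\C^d,\varphi\otimes1_d)$ to~\eqref{eq:higgs}.

Over the disc, the Higgs field of $\cH_V$ is consequently $\varpi^*((\varphi\otimes1_d)\oplus0)$. We take the characteristic polynomial of its trace-free part and apply the identity theorem.
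\end{proof}

\subsection{The Goldman form}

\begin{prop}\label{prop:goldman}
On $\cU$, the map $\Phi$ pulls the Goldman form of $B$ back to the Goldman form of $j^*B$.
\end{prop}

\begin{proof}
Let $R=\C[\varepsilon_1,\varepsilon_2]/(\varepsilon_1,\varepsilon_2)^2$. Write $A\in\GL_m(R)$ as
\[
 A=(1+\varepsilon_1x_1(A)+\varepsilon_2x_2(A))A_0,\qquad A_0\in\GL_m(\C).
\]
The maps $x_1,x_2$ are cocycles for the adjoint action of $A_0$. They define cohomology classes
\begin{equation}\label{eq:classes}
 \tr x_1,\quad \tr x_2,\quad \tr(x_1\cup x_2)
\end{equation}
with complex coefficients, of degrees $1,1,2$. These classes are compatible with stabilization and additive under direct sums. They are therefore primitive classes on $B\GL(R)^+$. In characteristic zero, such classes come from the spectrum $K(R)$, so they commute with transfer.

Two tangent vectors $v_1,v_2$ at $V$ define a deformation of $V$ over $R$. We form $\cL$ and $\cH_V$ over $R$. Let $Z$ be the complement of an open tubular neighborhood of $\Delta$ in $X\times C$, fibered over $C$. Since $1-\zeta$ is a unit, the fiberwise cohomology of $\cL$ is free and concentrated in degree one, and the boundary circle is acyclic. Poincar\'e duality identifies the fiberwise first homology with $\cH_V$. Theorem~\ref{thm:dww} gives
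\[
 [\cH_V]=-\tau^*[\cL].
\]

Let $\kappa$ be one of the classes~\eqref{eq:classes}. The factor $\widetilde h$ is not deformed, so $\kappa(\cL)=d\,\mathrm{pr}_X^*\kappa(V)$. The outward normal field of $Z$ extends over the tubular neighborhood with a zero of index one along $\Delta$. Hence the relative Euler class maps to $\mathrm{pr}_X^*e(TX)-[\Delta]$ in $H^2(X\times C)$. For a class $\beta$ of positive degree on $X$, we have $e(TX)\cup\beta=0$, and so
\[
 \tau^*\mathrm{pr}_X^*\beta=-\mathrm{pr}_{C*}([\Delta]\cup\mathrm{pr}_X^*\beta)=-\varpi^*\beta.
\]
It follows that $\kappa(\cH_V)=d\,\varpi^*\kappa(V)$. Applying this to all three classes gives
\[
 \varpi^*B(\Phi_*v_1\cup\Phi_*v_2)
 =\varpi^*\Bigl(d\tr(v_1\cup v_2)-\frac{d^2}{N}\tr v_1\cup\tr v_2\Bigr).
\]
The expression in parentheses is $(j^*B)(v_1\cup v_2)$, and $\varpi^*$ is injective.
\end{proof}

\subsection{Proofs of the first two theorems}

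\begin{proof}[Proof of Theorem~\ref{thm:A}]
Lemma~\ref{lem:morphism} gives the equivariant morphism. If $\varphi$ has eigenvalues $\lambda_1,\ldots,\lambda_r$, then the trace-free part of $(\varphi\otimes1_d)\oplus0$ has eigenvalues $\lambda_i-\eta$ and $-\eta$, where $\eta=(d/N)\sum\lambda_i$. A bound on the latter gives a bound on the $\lambda_i$. Proposition~\ref{prop:spectral} and properness of the Hitchin map for $\GL_r(\C)$ show that $\Phi$ is proper. A proper morphism of affine varieties is finite.

There are only countably many conjugacy classes of representations with finite image. The remarks after Definition~\ref{defn:U} therefore give the assertion on Zariski density.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Parts (1) and (2) are Propositions~\ref{prop:scaling} and~\ref{prop:spectral}. On $\cU$, the morphism $\Phi$ is holomorphic for $J$. It commutes with multiplication of the Higgs field by $i$, so it is holomorphic for $K$, and hence for $I=JK$. By Proposition~\ref{prop:goldman}, it preserves $\omega_I$. It therefore preserves the metric, which proves (3).

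Since $\Phi|_{\cU}$ preserves $\omega_I$ and the circle action, it pulls a moment map back to a moment map. Thus $E_{\Phi(V)}(X)-E_{j\circ V}(X)$ is constant on the connected set $\cU$, and by continuity on all of $\cX(\GL_r(\C))$. By (2), the representations $\Phi(V)$ and $j\circ V$ have the same Hopf differential on every curve. Their energy functions have the same differential on $\cT$, so the constant is independent of $X$.
\end{proof}

\section{Anosov families}\label{sec:anosov}
When $\ell$ is large, $\zeta$ is close to $1$, and the convolution is close to an extension of a unitary cocycle by $V$ tensored with a unitary cocycle. The rank grows with $\ell$, so all estimates must be independent of dimension.

We use the roughness of exponential dichotomies~\cite[Section~7.6]{Hen81}. Suppose that a two-sided sequence of operators has an exponential dichotomy. Then every sufficiently small uniform perturbation has one, and its dichotomy projections are close to the original ones. The allowed size of the perturbation and the new constants depend only on the original constants.

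\begin{prop}\label{prop:anosov}
Let $\rho\colon\pi\to\SL_2(\C)$ be quasi-Fuchsian. There is $\ell_0$ such that $\Phi(\rho\otimes U)$ is $nd$-Anosov for every prime $\ell\geq\ell_0$, every $n\geq1$, and every $U\colon\pi\to\Un(n)$.
\end{prop}

\begin{proof}
Put $V=\rho\otimes U$ and $\epsilon=|1-\zeta|$. The representation $L$ is the tensor product of $\rho$ with a unitary representation of dimension $nd$. We give $\cK_V\subset M^{2g}$ the induced Hermitian norm. All implied constants below depend only on $\rho$.

For each letter $s\in\{a_i^{\pm1},b_i^{\pm1}\}$, fix $\phi_s\in\cP$ over $s$, independently of $\ell$. Write $R_s=R_{\phi_s}$. For each generator $y$, write $\phi_s(y)=n_y\,sys^{-1}$ as in Section~\ref{sec:heis}. For $u\in\cK_V$ we have $u(xcx^{-1})=(1-\zeta)u(x)$. Hence
\[
 u(n_y)=O(\epsilon)\|u\|,\qquad L(n_y)=1+O(\epsilon).
\]
By~\eqref{eq:inner}, we may take $W_{\phi_s}=L(s)D_s$, where $D_s$ is unitary, acts only on $\C^d$, and commutes with every $L(y)$ up to $O(\epsilon)$. Let $D_s$ act diagonally on $M^{2g}$. Then $D_s\delta=\delta D_s+O(\epsilon)$, and the cocycle rule gives
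\begin{equation}\label{eq:approx}
 R_su=D_s^{-1}\Bigl(u+\delta\bigl(L(s)^{-1}u(s)\bigr)\Bigr)+O(\epsilon)\|u\|.
\end{equation}

Since $\rho(a_1)$ has no eigenvalue of modulus one, the inverse of $1-L(a_1)$ is uniformly bounded. In particular, $\delta\colon M\to M^{2g}$ is uniformly bounded below. Moreover $\delta v(c)=O(\epsilon)\|v\|$. The formula in Lemma~\ref{lem:coordinates} lets us correct the $b_1$-coordinate of $\delta$ to obtain a linear map
\[
 \delta'\colon M\longrightarrow\cK_V,\qquad \delta'=\delta+O(\epsilon).
\]
Let $M_0$ be the orthogonal complement of $\delta'M$ in $\cK_V$. For small $\epsilon$, the resulting isomorphism $M\oplus M_0\to\cK_V$ and its inverse are uniformly bounded.

Equation~\eqref{eq:approx} gives
\[
 R_s\delta'v=\delta'\bigl(D_s^{-1}L(s)^{-1}v\bigr)+O(\epsilon)\|v\|.
\]
For $u\in M_0$, the vector $D_s^{-1}u$ is orthogonal to $\delta'M$ up to $O(\epsilon)\|u\|$. The $M_0$-component of $R_su$ therefore has norm $(1+O(\epsilon))\|u\|$. On $M\oplus M_0$ we obtain
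\begin{equation}\label{eq:block}
 R_s=\begin{pmatrix}\rho(s)^{-1}\otimes P_s&O(1)\\0&Q_s\end{pmatrix}+O(\epsilon),
\end{equation}
with $P_s$ and $Q_s$ unitary.

Every element of $\pi$ is represented by a subword of a two-sided infinite word $(s_i)$ that is quasi-geodesic with fixed constants. To see this, follow a complete geodesic through two orbit points in the hyperbolic plane. Since $\rho$ is quasi-Fuchsian, the sequences $\rho(s_i)^{-1}$ along these words have exponential dichotomies with uniform constants. They have one expanding and one contracting line, with exponential rates at least $2\mu$ for some $\mu>0$.

Multiply the block diagonal part of~\eqref{eq:block} by $e^{-\mu}$. The resulting sequences have uniform exponential dichotomies, with expanding spaces of dimension $nd$. A fixed rescaling of the summand $M_0$ makes the upper right block of~\eqref{eq:block} as small as required. For large $\ell$, the error term is then as small as required. By roughness, the sequences $e^{-\mu}R_{s_i}$ also have uniform exponential dichotomies with expanding spaces of dimension $nd$.

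The ratio of the singular values of $R_{s_m}\cdots R_{s_1}$ with indices $nd$ and $nd+1$ is consequently at least $C^{-1}e^{\nu m}$, for uniform constants $C,\nu>0$. This product represents $\Phi(V)(s_1\cdots s_m)^{-1}$, which proves the Anosov property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The character of $\rho$ vanishes nowhere on $\pi$, so the character of $\rho\otimes U$ determines that of $U$. Part (1) follows because $\Phi$ is finite.

The Anosov property is Proposition~\ref{prop:anosov}. In particular, $\sigma_U$ has infinite image. It is then Zariski dense exactly when its adjoint representation is irreducible, which is an open condition on $U$.

The unitary representations $U_0$ that are irreducible on $\pi_\ell$ are dense in $\mathcal N_n$. For such $U_0$, the semisimple representation $\rho\otimes U_0$ is also irreducible on $\pi_\ell$. Indeed, the adjoint representation of $\rho|_{\pi_\ell}$ is irreducible and unbounded, so it has no nonzero equivariant map to $\End U_0$. The commutant of $(\rho\otimes U_0)|_{\pi_\ell}$ is therefore scalar. Proposition~\ref{prop:dense} shows that $\sigma_{U_0\otimes\chi}$ is Zariski dense for almost every unitary character $\chi$. This completes (2).

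If $(E,\varphi)$ is the Higgs bundle of $\rho$ on $X$, then $\rho\otimes U$ has Higgs field $\varphi\otimes1$ and the tensor product harmonic metric. The energy and characteristic polynomial of $j\circ(\rho\otimes U)$ are thus independent of $U$. Theorem~\ref{thm:B} gives (3) and (4). Finally, the moduli of the eigenvalues of $\rho(\gamma)\otimes U(\gamma)$ do not depend on $U$, so Proposition~\ref{prop:jordan} gives (5).
\end{proof}

\begin{thebibliography}{DWW03}

\bibitem[BPS21]{BPS21} C.~Blanchet, M.~Palmer, and A.~Shaukat, \emph{Heisenberg homology on surface configurations}, arXiv:2109.00515.

\bibitem[BPS19]{BPS19} J.~Bochi, R.~Potrie, and A.~Sambarino, \emph{Anosov representations and dominated splittings}, J. Eur. Math. Soc. \textbf{21} (2019), 3343--3414.

\bibitem[BC17]{BC17} M.~Bridgeman and R.~Canary, \emph{Simple length rigidity for Kleinian surface groups and applications}, Comment. Math. Helv. \textbf{92} (2017), 715--750.

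\bibitem[BCL20]{BCL20} M.~Bridgeman, R.~Canary, and F.~Labourie, \emph{Simple length rigidity for Hitchin representations}, Adv. Math. \textbf{360} (2020), 106901.

\bibitem[Cao26]{Cao26} S.~Cao, \emph{Stratification of the universal moduli space of $\SL_r(\C)$-Higgs bundles}, arXiv preprint, October 2026.

\bibitem[CTW25]{CTW25} B.~Collier, J.~Toulisse, and R.~Wentworth, \emph{Higgs bundles, isomonodromic leaves and minimal surfaces}, arXiv:2512.07152.

\bibitem[DK00]{DK00} F.~Dal'Bo and I.~Kim, \emph{A criterion of conjugacy for Zariski dense subgroups}, C. R. Acad. Sci. Paris S\'er. I \textbf{330} (2000), 647--650.

\bibitem[Del79]{Del79} P.~Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. \textbf{33}, Part~2 (1979), 247--289.

\bibitem[DPS16]{DPS16} R.~Donagi, T.~Pantev, and C.~Simpson, \emph{Direct images in non abelian Hodge theory}, arXiv:1612.06388.

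\bibitem[DWW03]{DWW03} W.~Dwyer, M.~Weiss, and B.~Williams, \emph{A parametrized index theorem for the algebraic $K$-theory Euler class}, Acta Math. \textbf{190} (2003), 1--104.

\bibitem[FM12]{FM12} B.~Farb and D.~Margalit, \emph{A Primer on Mapping Class Groups}, Princeton University Press, 2012.

\bibitem[GW07]{GW07} W.~Goldman and R.~Wentworth, \emph{Energy of twisted harmonic maps of Riemann surfaces}, Contemp. Math. \textbf{432} (2007), 45--61.

\bibitem[Hen81]{Hen81} D.~Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. \textbf{840}, Springer, 1981.

\bibitem[Hil26]{Hil26} \emph{Simple Hilbert length rigidity for Hitchin representations}, arXiv:2612.16684.

\bibitem[HN23]{HN23} K.~Hiroe and H.~Negami, \emph{Long--Moody construction of braid representations and Katz middle convolution}, arXiv:2303.05770.

\bibitem[Hit87]{Hit87} N.~Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. (3) \textbf{55} (1987), 59--126.

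\bibitem[Hit26]{Hit26} N.~Hitchin, \emph{A universal Higgs bundle moduli space}, J. Geom. Phys. \textbf{229} (2026), 105955.

\bibitem[Inv26]{Inv26} \emph{Invariant subvarieties, reflection groups, and non-abelian Hodge theory}, arXiv:2612.23333.

\bibitem[KLP18]{KLP18} M.~Kapovich, B.~Leeb, and J.~Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings}, Geom. Topol. \textbf{22} (2018), 3827--3923.

\bibitem[Kat96]{Kat96} N.~Katz, \emph{Rigid Local Systems}, Ann. of Math. Stud. \textbf{139}, Princeton University Press, 1996.

\bibitem[Kod67]{Kod67} K.~Kodaira, \emph{A certain type of irregular algebraic surfaces}, J. Analyse Math. \textbf{19} (1967), 207--215.

\bibitem[Lab08]{Lab08} F.~Labourie, \emph{Cross ratios, Anosov representations and the energy functional on Teichm\"uller space}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{41} (2008); arXiv:math/0512070.

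\bibitem[LL24]{LL24} A.~Landesman and D.~Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. \textbf{37} (2024), 683--729.

\bibitem[Sab05]{Sab05} C.~Sabbah, \emph{Polarizable twistor $\mathcal D$-modules}, Ast\'erisque \textbf{300} (2005).

\bibitem[Sim92]{Sim92} C.~Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES \textbf{75} (1992), 5--95.

\bibitem[Sim93]{Sim93} C.~Simpson, \emph{Some families of local systems over smooth projective varieties}, Ann. of Math. (2) \textbf{138} (1993), 337--425.

\bibitem[Sim94]{Sim94} C.~Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES \textbf{80} (1994), 5--79.

\bibitem[Sim09]{Sim09} C.~Simpson, \emph{Katz's middle convolution algorithm}, Pure Appl. Math. Q. \textbf{5} (2009), 781--852.

\bibitem[Sle21]{Sle21} I.~Slegers, \emph{The energy spectrum of metrics on surfaces}, arXiv:2104.09450.

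\bibitem[Tol12]{Tol12} D.~Toledo, \emph{Hermitian curvature and plurisubharmonicity of energy on Teichm\"uller space}, Geom. Funct. Anal. \textbf{22} (2012), 1015--1032.

\bibitem[Wen07]{Wen07} R.~Wentworth, \emph{Energy of harmonic maps and Gardiner's formula}, Contemp. Math. \textbf{432} (2007), 221--229.

\end{thebibliography}
\end{document}
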